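\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{The Geometric Condition for Exponential Stability of a Wave Equation with Kelvin-Voigt Damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when a smooth Kelvin-Voigt damping stabilizes the wave equation exponentially. On a closed manifold this happens if and only if every geodesic passes through a point where the damping coefficient is positive or vanishes to order at most four. Thus the usual geometric control condition is not necessary. The corresponding condition is sufficient in every smooth domain, and necessary in strictly convex plane domains. If four is replaced by two, and in particular under the usual geometric control condition, the semigroup is eventually differentiable, in any dimension. The main tool is a non-concentration estimate, obtained by comparing the damped evolution with an average of unitary ones.

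\vskip 4mm
\noindent{\bf Keywords.} wave equation; Kelvin-Voigt damping; exponential stability; geometric control; eventual differentiability

\vskip 4mm
\noindent{\bf AMS subject classification:} Primary 35B40; Secondary 35L05, 47D06, 93D23
\end{abstract}

\section{Introduction}

This paper is concerned with the stability and regularity of waves under local Kelvin-Voigt damping. Let $\overline\Omega$ be a compact connected smooth Riemannian manifold of dimension $d\ge2$, with interior $\Omega$ and possibly empty boundary $\Gamma$; a smooth bounded domain of $\R^d$ is the basic example. We regard $\overline\Omega$ as part of a closed manifold $\widetilde\Omega$ of the same dimension. The system is
\begin{equation}\label{system}
\left\{\begin{array}{ll}
y_{tt}-\Div[\nabla y+a(x)\nabla y_t]=0&\text{in }(0,\infty)\times\Omega,\\
y=0&\text{on }(0,\infty)\times\Gamma,\\
y(0)=y^0,\quad y_t(0)=y^1&\text{in }\Omega.
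\end{array}\right.
\end{equation}
We always assume that
\begin{equation}\label{hyp}
a\in C^4(\widetilde\Omega),\qquad a\ge0\ \text{ on }\widetilde\Omega,\qquad a\not\equiv0\ \text{ in }\Omega .
\end{equation}
The energy and its dissipation are
\[
E(t)=\frac12\int_\Omega\big(|\nabla y|^2+|y_t|^2\big)dx,\qquad E'(t)=-\int_\Omega a\,|\nabla y_t|^2dx .
\]
Let $\HH=H^1_0(\Omega)\times L^2(\Omega)$, with $\|(y_1,y_2)\|_\HH^2=\|\nabla y_1\|^2+\|y_2\|^2$. If $\Gamma=\emptyset$, then $H^1_0=H^1$, and we keep in $\HH$ only pairs of functions with mean zero. System \eqref{system} is solved by the contraction semigroup $e^{t\A}$, where
\[
\A(y_1,y_2)=\big(y_2,\Div(\nabla y_1+a\nabla y_2)\big),\qquad D(\A)=\{Y\in\HH:\ \A Y\in\HH\}.
\]

For a continuous viscous damping $a(x)y_t$, exponential stability is governed by the geometric control condition (GCC): every ray of geometric optics meets $\{a>0\}$ (\cite{BLR}). The Kelvin-Voigt damping is unbounded, and the way in which $a$ vanishes also matters. For a string with $a=x_+^\alpha$, the decay is polynomial when $\alpha<1$ (\cite{HLZ}). When $\alpha>1$, the decay rates of the eigenmodes tend to infinity with the frequency (\cite{Renardy}) and the semigroup is eventually differentiable (\cite{LLZ}). In higher dimensions, Liu and Rao \cite{LR} proved exponential stability for a regular damping acting near the whole boundary. It was obtained under GCC by Burq and Christianson \cite{BC}, and then by Burq and Sun \cite{BS} for every $a\in C^1$ with $|\nabla a|\le Ca^{1/2}$. A jump of $a$ can destroy it (\cite{BS2}). With no geometric assumption, Robbiano and Zhang \cite{RZ} proved logarithmic decay for smooth $a$, and Burq \cite{Burq} found the optimal power of the logarithm; see also \cite{AHR}.

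To our knowledge, two questions have remained open in dimension $d\ge2$, even for smooth $a$. Which dampings give exponential stability? Does the smoothing effect of the string persist? The answers involve the order of vanishing $\ord_xa$, the least $j\ge0$ such that some derivative of $a$ of order $j$ is nonzero at $x$. For even $k\ge2$ and $a\in C^k$, put
\[
\omega_k=\{x\in\Omega:\ \ord_xa\le k\}\cup\{x\in\Gamma:\ \ord_xa\le2\}.
\]
These sets are open in $\overline\Omega$ and contain $\{a>0\}$. A {\bf ray} is the projection on $\overline\Omega$ of a maximal generalized bicharacteristic of Melrose and Sj\"ostrand \cite{MS}, traversed at unit speed. It is {\bf transversal} if it is nowhere tangent to $\Gamma$. A set {\bf controls} $\Omega$ if every ray meets it. Strict convexity of $\Gamma$ means that its second fundamental form is positive definite. Our main result is the following.

\begin{theorem}\label{th-exp}
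If $\omega_4$ controls $\Omega$, then $e^{t\A}$ is exponentially stable. If $e^{t\A}$ is exponentially stable, then every transversal ray meets $\omega_4$. Moreover,
\[
e^{t\A}\text{ is exponentially stable}\quad\Longleftrightarrow\quad\omega_4\text{ controls }\Omega
\]
in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $\Gamma=\emptyset$;
\item[\rm(ii)] $\Gamma$ is strictly convex and $d=2$;
\item[\rm(iii)] $\Gamma$ is strictly convex and $a|_\Gamma$ has no zero of order exactly four.
\end{enumerate}
\end{theorem}

The number four arises because a wave of frequency $\lambda$ is damped at the rate $\lambda^2a$, while a beam has width $\lambda^{-1/2}$. Smaller orders give smoothing, and larger ones give polynomial decay.

\begin{theorem}\label{th-diff}
Suppose that $\omega_2$ controls $\Omega$, which is the case under GCC. Then $e^{t\A}$ is eventually differentiable: there is $t_0$ such that $e^{t\A}\HH\subset D(\A)$ for $t>t_0$. The spectrum of $\A$ lies in a region $\Re z\le C-c\log(1+|\Im z|)$ with $c>0$, and the growth bound of $e^{t\A}$ equals the spectral bound of $\A$.
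\end{theorem}

\begin{theorem}\label{th-poly}
Let $k\ge6$ be even and $a\in C^k(\widetilde\Omega)$. If $\omega_k$ controls $\Omega$, then
\[
\|e^{t\A}Y_0\|_\HH\le C(1+t)^{-2/(k-4)}\|Y_0\|_{D(\A)},\qquad t\ge0,\quad Y_0\in D(\A).
\]
The exponent is optimal for $a=x_3^k$ on the sphere $S^2$.
\end{theorem}

For example, in the unit disc, $a=x_2^4$ gives exponential stability although it vanishes on a whole periodic ray, while $a=x_2^6$ does not. The coefficient $(1-|x|^2)^2$ gives exponential stability and $(1-|x|^2)^4$ does not, so boundary points must indeed be treated differently in $\omega_4$. We do not settle the necessity of the condition for rays tangent to $\Gamma$ outside cases (ii) and (iii), nor the converse of Theorem \ref{th-diff}.

The proofs go through resolvent estimates. Section 2 contains a priori estimates and an escape function. In Section 3 we show that quasimodes of the damped operator cannot concentrate near zeros of $a$ of finite order. For quasimodes of the Laplacian, non-concentration near submanifolds at the scale $\lambda^{-1/2}$ is due to Burq and Zuily \cite{BZ}. Here the damping is too large to be treated as a source term, and the zero set may be singular, so a different argument is needed. Section 4 gives the resolvent estimates, and Section 5 the necessary conditions.

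We write $\|\cdot\|_V$ and $(\cdot\,|\,\cdot)_V$ for the norm and inner product of $L^2(V)$, and omit $V$ when it is the whole space. The notation $f\lesssim g$ means $f\le Cg$ with $C$ independent of the frequency. We set $D_j=-i\partial_j$, sum over repeated indices, and denote by $\partial_n$ the outward normal derivative. Boundary terms are absent when $\Gamma=\emptyset$.

\section{Preliminaries}

A nonnegative function on $\R^d$ with bounded fourth derivatives is a finite sum of squares of functions with bounded second derivatives. This theorem is due to Fefferman and Phong \cite{FP}; see \cite{LM} for a proof. Using a partition of unity $\sum\chi_l^2=1$, we fix
\begin{equation}\label{sos}
\sigma=(\sigma_1,\dots,\sigma_N)\in C^{1,1}(\widetilde\Omega;\R^N)\quad\text{with}\quad a=|\sigma|^2 .
\end{equation}
Then $|\nabla a|\le2a^{1/2}|\nabla\sigma|$. At a zero of $a$, the Hessian of $a$ is $2\sum d\sigma_j\otimes d\sigma_j$. Hence $\omega_2=\{a+|\nabla\sigma|^2>0\}\cap\overline\Omega$.

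\subsection{The semiclassical problem}

For $z\notin\R$ let $P(z)=-\Div((1+za)\nabla)+z^2:H^1_0\to H^{-1}$. By complex conjugation we only need $\Im z>0$. At high frequencies we write
\[
z=ih^{-1}-\beta,\qquad 0\le\beta\le\log(1/h),\qquad\zeta=1+ih\beta,\qquad b=a/h,
\]
with $h>0$ small, and
\[
P=h^2P(z)=-h^2\Div\big((1+i\zeta b)\nabla\big)-\zeta^2,\qquad P_0=-h^2\Delta-1 .
\]
Let $|w|_1=|w|+|h\nabla w|$ and $\|w\|_1=\|\,|w|_1\|$. This is the norm of $H^1_h$, whose dual is $H_h^{-1}$.

Suppose that $Pu=f\in L^2$, and let $\phi\ge0$ be Lipschitz. Multiply the equation by $\zeta^{-1}\phi\overline u$ and integrate. The real and imaginary parts give
\begin{align}
&\Big|\int\phi|u|^2-|\zeta|^{-2}\int\phi|h\nabla u|^2\Big|\le e(\phi),\label{re}\\
&\int b\phi|h\nabla u|^2\le2h\beta\int\phi|u|^2+2e(\phi),\label{im}
\end{align}
where $e(\phi)=\|f\|\|\phi u\|+\int(1+b)|h\nabla\phi||h\nabla u||u|$.

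\begin{lemma}\label{lem-red}
We have $i\R\subset\rho(\A)$. If $M\ge1$ and $\|u\|\le M\|Pu\|$ for all $u\in H^2\cap H^1_0$, then $z\in\rho(\A)$ and $\|(\A-z)^{-1}\|\lesssim hM$.
\end{lemma}

\begin{proof}
Solving a Poisson equation shows that $0\in\rho(\A)$. For $z\notin\R$, the equation $(\A-z)(y_1,y_2)=F=(f_1,f_2)$ is equivalent to
\begin{equation}\label{reduction}
P(z)y_2=-\Delta f_1-zf_2,\qquad zy_1=y_2-f_1 .
\end{equation}
Since $\Im[z^{-1}(1+za)]=\Im z^{-1}\ne0$, the operator $P(z)$ is Fredholm of index zero. If $z\in i\R$ and $P(z)u=0$, then $a\nabla u=0$. So $\Delta u=z^2u$ in $\Omega$ and $u=0$ on $\{a>0\}$, and $u=0$ by unique continuation. This proves the first claim.

Under the second hypothesis $P$ is injective, hence invertible. As in \eqref{re}, $\|h\nabla u\|^2\le2\|u\|^2+2|\langle Pu,u\rangle|$. Thus $P^{-1}=O(M)$ from $L^2$ to $H^1_h$, by transposition from $H_h^{-1}$ to $L^2$, and by the same inequality from $H_h^{-1}$ to $H^1_h$. Now \eqref{reduction} gives $\|y_2\|_1\lesssim hM\|F\|_\HH$ and $\|\nabla y_1\|\le\|y_2\|_1+h\|F\|_\HH$.
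\end{proof}

\subsection{A priori estimates}

We consider functions $u$ satisfying
\begin{equation}\label{quasi}
u\in H^2\cap H^1_0,\qquad\|u\|=1,\qquad Pu=f,\qquad\|f\|\le h .
\end{equation}
The notation $X\prec Y$ means $X\le C(1+\beta)^CY$. As in \cite{BC,BS}, we cut off the strongly damped region. Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set
\begin{equation}\label{def-v}
v=\chi(b)u,\qquad R=(P_0+ib-2ih\beta)v .
\end{equation}

\begin{lemma}\label{lem-apriori}
Assume \eqref{quasi}. Then $\|u\|_1+\|v\|_1\lesssim1$, $\|u-v\|\prec h^{1/2}$, and
\begin{align}
&\|a^{1/2}h\nabla u\|+\|a^{1/2}|v|_1\|\prec h,\qquad\|b^{3/2}u\|_{\{b\le2\}}\prec h^{5/6},\label{ap1}\\
&|R|\lesssim\ind_{\{b\le2\}}\big(|f|+|\nabla a||h\nabla u|+(b^2+h^2\beta^2)|u|\big),\qquad\|R\|\prec h .\label{ap2}
\end{align}
\end{lemma}

\begin{proof}
The choice $\phi=1$ in \eqref{re}--\eqref{im} gives $\|h\nabla u\|\lesssim1$ and $\|a^{1/2}h\nabla u\|\prec h$. Since $|h\nabla b|=|\nabla a|\lesssim a^{1/2}$, a weight $\phi=\phi(b)$ satisfies
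\[
e(\phi)\prec h\big(\|\phi(b)u\|+\|(1+b)\phi'(b)u\|\big).
\]
Let $m=b/(1+b)$. Then \eqref{re} with $\phi=m$ gives $\int m|u|^2\prec h$. Both $\phi=m^4$ and $\phi=m^4/b$ satisfy $\phi+(1+b)|\phi'|\lesssim m^2$. Use the first in \eqref{re} and the second in \eqref{im}. We get $\|m^2u\|^2\prec h\|m^2u\|$. Consequently
\[
\int_{\{b\le2\}}b|u|^2+\int_{\{b\ge1\}}|u|^2\prec h,\qquad\int_{\{b\le2\}}b^4|u|^2\prec h^2 .
\]
With H\"older's inequality and $h\nabla v=\chi(b)h\nabla u+\chi'(b)u\nabla a$, this proves every claim before \eqref{ap2}.

Next, the equation reads $-(1+i\zeta b)h^2\Delta u=\zeta^2u+f+i\zeta\nabla a\cdot h\nabla u$. We have $|1+i\zeta b|\ge1/2$, and for $b\le2$,
\[
\zeta^2(1+i\zeta b)^{-1}=1+2ih\beta-ib+O(b^2+h^2\beta^2).
\]
Moreover
$[h^2\Delta,\chi(b)]u=2\chi'(b)\nabla a\cdot h\nabla u+\big(h\chi'(b)\Delta a+\chi''(b)|\nabla a|^2\big)u$,
which is supported in $\{1\le b\le2\}$. This gives \eqref{ap2}.
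\end{proof}

For $w,w'\in H^2\cap H^1_0$ and a real Lipschitz vector field $X$, Rellich's identity reads
\begin{equation}\label{rellich}
(P_0w\,|\,hXw')+(hXw\,|\,P_0w')=-h\big((X\cdot n)h\partial_nw\,|\,h\partial_nw'\big)_\Gamma+O(h\|w\|_1\|w'\|_1).
\end{equation}
Put $T(w)=h^{1/2}\|h\partial_nw\|_\Gamma$. Taking $X=n$ on $\Gamma$, we obtain
\begin{equation}\label{trace}
T(w)^2\lesssim\|P_0w\|\|w\|_1+h\|w\|_1^2 .
\end{equation}
The next lemma gains a power of $h$ on $\omega_2$.

\begin{lemma}\label{lem-sub}
Assume \eqref{quasi} and let $w_j=h^{-1}\sigma_jv$. Then
\[
\|P_0v\|+T(v)\prec h^{1/4},\qquad\|w_j\|_1\prec1,\qquad
\|P_0w_j\|+T(w_j)+\big\||\nabla\sigma|\,|v|_1\big\|\prec h^{1/16}.
\]
In particular, $\|v\|_{\omega'}\prec h^{1/16}$ for each compact set $\omega'\subset\omega_2$.
\end{lemma}

\begin{proof}
Lemma \ref{lem-apriori} gives $\|w_j\|_1\prec1$, $\|P_0v\|\prec h^{1/2}$ and $\|b^{1/2}P_0v\|\prec h^{5/6}$. By \eqref{trace}, $T(v)\prec h^{1/4}$. With $X=\nabla\sigma_j$,
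\[
P_0w_j+2hXv=h^{-1}\sigma_jP_0v-h(\Delta\sigma_j)v,\qquad\text{so}\qquad\|P_0w_j+2hXv\|\prec h^{1/3}.
\]
In particular $T(w_j)\prec1$. Apply \eqref{rellich} to $w_j$ and $v$:
\[
\|hXv\|^2\prec h^{1/3}+\|P_0v\|+T(w_j)T(v)+h\prec h^{1/4}.
\]
Hence $\|P_0w_j\|\prec h^{1/8}$, and \eqref{trace} now gives $T(w_j)\prec h^{1/16}$. Integrating by parts,
\[
\int|\nabla\sigma_j|^2|v|^2=-\int\sigma_j\Div(|v|^2X)\lesssim\|w_j\|\big(\|hXv\|+h\big)\prec h^{1/8}.
\]
Finally, pairing $P_0v$ with $|\nabla\sigma_j|^2v$ gives the same bound for $\int|\nabla\sigma_j|^2|h\nabla v|^2$.
\end{proof}

\subsection{Escape function and G\aa rding inequality}

Near $\Gamma$ we use normal coordinates $(r,x')$, with $r>0$ in $\Omega$. The symbol of $P_0$ is
\[
p=|\xi|^2-1=\xi_r^2-\varrho(r,x',\xi'),
\]
and $H_p$ denotes its Hamilton field. Let $Z_\Gamma=\{\varrho|_{r=0}\ge0\}\subset T^*\Gamma$. For a function $G(x,\xi)$, define on $Z_\Gamma$
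\begin{equation}\label{G1}
G_1=\frac12\int_{-1}^1(\partial_{\xi_r}G)(0,x',s\sqrt\varrho,\xi')\,ds .
\end{equation}
Thus $2\sqrt\varrho\,G_1$ is the jump of $G$ at a reflection. If $G$ is polynomial in $\xi$, replacing $\xi_r^2$ by $\varrho$ gives $G=G_0+G_1\xi_r$ on $\{p=0\}$ near $\Gamma$. Here $G_0,G_1$ are smooth functions of $(r,x',\xi')$, and $G_1$ extends \eqref{G1}.

We use the following form of the propagation theorem for measures. It is the main theorem of \cite{BDL}, applied to $dt\otimes\delta_{\tau=1}\otimes\mu$ and $dt\otimes\delta_{\tau=1}\otimes\nu$; see also \cite{MS,BL} for the smooth setting.

\begin{lemma}[\cite{BDL}]\label{lem-supp}
Let $\mu$ and $\nu$ be finite nonnegative measures on $\{p=0,\ x\in\overline\Omega\}$ and on $Z_\Gamma$. Suppose that
\begin{equation}\label{transport}
\int H_pG\,d\mu+\int G_1\,d\nu=0
\end{equation}
for all smooth $G$. Then $\supp\mu$ is a union of maximal generalized bicharacteristics.
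\end{lemma}

By duality this yields a smooth escape function. The relation between escape functions and GCC was studied in \cite{Miller}.

\begin{lemma}\label{lem-escape}
Let $\omega$ be open in $\overline\Omega$ and control $\Omega$. There are a real $G\in C^\infty(T^*\widetilde\Omega)$, polynomial in $\xi$, and a smooth $\theta(x)\ge0$ with $\supp\theta\cap\overline\Omega\subset\omega$, such that $G_1>0$ on $Z_\Gamma$ and
\[
G\ge0,\quad H_pG+\theta\ge1\qquad\text{on }\{p=0\}\text{ over a neighborhood of }\overline\Omega .
\]
\end{lemma}

\begin{proof}
Let $Z=\{p=0,\ x\in\overline\Omega\setminus\omega\}$. The pairs $(H_pG,G_1)$, with $G$ real and polynomial in $\xi$, form a subspace of $C(Z)\times C(Z_\Gamma)$. Suppose that it contains no pair of strictly positive functions. By the Hahn-Banach theorem, there are nonnegative measures $\mu$ on $Z$ and $\nu$ on $Z_\Gamma$, not both zero, satisfying \eqref{transport} for these $G$. By density in $C^1$ on compact sets, \eqref{transport} holds for all smooth $G$. Since no ray avoids $\omega$, Lemma \ref{lem-supp} gives $\mu=0$. Taking $G=\xi_r$ near $\Gamma$ gives $\nu=0$, a contradiction.

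So some $G$ satisfies $H_pG\ge2$ on $Z$ and $G_1>0$ on $Z_\Gamma$. Add a large constant to $G$. Then choose $\theta$ large on the projection of $\{p=0,\ x\in\overline\Omega,\ H_pG\le3/2\}$, which is a compact subset of $\omega$.
\end{proof}

We use the semiclassical calculus of \cite{Zworski}. For $l=1,2$, let $\mathcal O^l$ be the class of operators
\[
B=c(x)+B_*+\sum_{j=0}^lB_j(hD_r)^j .
\]
Here $c$ is smooth, $B_*$ is an $h$-pseudo-differential operator supported away from $\Gamma$, and the $B_j$ are tangential $h$-pseudo-differential operators supported near $\Gamma$. The symbols of $B_*$ and $B_j$ are supported in fixed compact sets. We say that $B$ has size $M$ if sufficiently many derivatives of $c$ and of these symbols are $O(M)$.

The kernels of $B_*$ and $B_j$ are $O\big(Mh^{-d'}(1+\dist/h)^{-d'-3}\big)$, with $d'=d$ and $d'=d-1$ respectively. So, for $B\in\mathcal O^1$, Taylor's formula and Schur's test give
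\begin{align}
\|\phi Bw\|&\lesssim M\big(\|\phi|w|_1\|+h\|w\|_1\big)&&\text{if $\phi$ is Lipschitz},\label{schur1}\\
\|[\phi,B]w\|&\lesssim Mh\big(\||\nabla\phi|\,|w|_1\|+h\|w\|_1\big)&&\text{if }\phi\in C^{1,1}.\label{schur2}
\end{align}

\begin{lemma}\label{lem-garding}
Let $B\in\mathcal O^2$ have size $M$ and a real principal symbol which is nonnegative on $\{p=0\}$ over a fixed neighborhood of $\overline\Omega$. Then, for $w\in H^2\cap H^1_0$,
\[
\Re(Bw\,|\,w)\ge-CM\|w\|_1\big(\|P_0w\|+T(w)+h\|w\|_1\big).
\]
\end{lemma}

\begin{proof}
After multiplying $B$ by a cutoff equal to $1$ near $\overline\Omega$, we may assume the sign condition over all of $\widetilde\Omega$. Let $\underline w\in H^1(\widetilde\Omega)$ be the extension of $w$ by zero. Green's formula and the trace theorem give $\|P_0\underline w\|_{H_h^{-1}}\lesssim\|P_0w\|+T(w)$. Let $\psi\in C_0^\infty((-\frac12,\frac12))$ equal $1$ near $0$, and put $w'=\psi(P_0)\underline w$. By the spectral theorem on $\widetilde\Omega$,
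\[
\|\underline w-w'\|_{H^1_h}+\|P_0w'\|\lesssim\|P_0w\|+T(w).
\]
We have $(Bw\,|\,w)=\langle B\underline w,\underline w\rangle$ because $w|_\Gamma=0$, and $B=O(M):H^1_h\to H_h^{-1}$. So we may replace $\underline w$ by $w'$. On $w'$, up to $O(Mh)$, the operator $B$ acts as a pseudo-differential operator with a compactly supported symbol. This symbol can be written $c_++c'p$ with $c_+\ge0$. The sharp G\aa rding inequality concludes the proof.
\end{proof}

\section{Non-concentration Estimate}

We first prove an estimate on $\R^d$ at unit scale. It is uniform with respect to the energy and to the size of the damping.

\begin{definition}
Let $0<\eps<1$. A measurable set $F\subset\R^d$ is {\bf $\eps$-flat} if there are measurable maps $n:\R^d\to S^{d-1}$ and $c:\R^d\to\R$ such that
\[
|n(x)\cdot s-c(x)|\le\eps\qquad\text{whenever }x+s\in F,\ |s|\le\eps^{-2}.
\]
\end{definition}

\begin{theorem}\label{th-nc}
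Let $g=(g^{jk})$ be a smooth real symmetric matrix on $\R^d$, with $g-I$ compactly supported and $\|g-I\|_\infty\le1/2$. Let $W:\R^d\to\R^N$ have bounded second derivatives, let $E\in\R$, and let $F$ be $\eps$-flat. Then every compactly supported $w\in H^2(\R^d)$ satisfies
\begin{equation}\label{nc}
\|w\|_F\le C_d\,\eps^{1/2}\|w\|+\big\|(g^{jk}D_jD_k-E+i|W|^2)w\big\|+C_\eps\mathcal R(w),
\end{equation}
where $C_d$ depends only on $d$, $C_\eps$ depends only on $d$ and $\eps$, and
\begin{align*}
\mathcal R(w)={}&\|g-I\|_\infty\|w\|+\|\nabla g\|_\infty(\|w\|+\|\nabla w\|)\\
&+\|\nabla^2g\|_\infty\|\nabla^2w\|+\|\nabla^2W\|_\infty(\|w\|+\|Ww\|).
\end{align*}
\end{theorem}

No bound on $W$ or $\nabla W$ enters the constants. The proof combines two known ideas. One is a phase space transform which linearizes a $C^{1,1}$ Hamiltonian, as in \cite{KT}. The other is the representation of a dissipative evolution as an average of unitary ones, familiar from open quantum systems \cite{Kos}.

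\begin{proof}
By density we may take $w\in C_0^\infty$. Let $f=(g^{jk}D_jD_k-E+i|W|^2)w$.

\medskip\noindent{\bf Step 1. Adding variables.}
Fix $\kappa_0\in C_0^\infty(B(0,1))$ with $\|\kappa_0\|=1$. For $(x,s,y)\in\R^{3d}$, set
\[
\kappa(s,y)=\eps^{d/2}\kappa_0(\eps^2s)\,\kappa_0\big((y-s)/\eps\big),\qquad\Phi(x,s,y)=\kappa(s,y)\,w(x+s).
\]
Then $\|\kappa\|=1$, $\|\Phi\|=\|w\|$ and $\|(\Delta_y-\Delta_s)\kappa\|\le C_d\,\eps$. Let $\Pi$ be multiplication by the indicator function of $\{|n(x)\cdot y-c(x)|\le2\eps\}$. On $\supp\kappa$ we have $|s|\le\eps^{-2}$ and $|y-s|\le\eps$. Therefore
\begin{equation}\label{nc1}
\|w\|_F\le\|\Pi\Phi\|.
\end{equation}

\noindent{\bf Step 2. The linearized equation.}
Define $H=H_0-\Delta_y-E$, where
\[
H_0\Phi=2g^{jk}(x)D_{s_j}D_{x_k}\Phi-g^{jk}(x)D_{s_j}D_{s_k}\Phi+\partial_lg^{jk}(x)D_{s_j}D_{s_k}(s_l\Phi).
\]
Leibniz' rule gives $H\Phi=\kappa\,[(g^{jk}D_jD_k-E)w](x+s)+\mathcal E$. Here, with $w$ evaluated at $x+s$,
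\begin{align*}
\mathcal E={}&\big[g^{jk}(x)+s_l\partial_lg^{jk}(x)-g^{jk}(x+s)\big]\kappa\,D_jD_kw+2\partial_lg^{jk}(x)\,D_{s_j}(s_l\kappa)\,D_kw\\
&+\big[\partial_lg^{jk}(x)D_{s_j}D_{s_k}(s_l\kappa)-\Delta_y\kappa-g^{jk}(x)D_{s_j}D_{s_k}\kappa\big]w .
\end{align*}
Thus $\|\mathcal E\|\le C_d\,\eps\|w\|+C_\eps\mathcal R(w)$. We also linearize $W$. Put
\[
V(x,s)=|W(x)+s_l\partial_lW(x)|^2,\qquad\rho=V^{1/2}-|W(x+s)|,
\]
so that $|\rho|\le C_d\|\nabla^2W\|_\infty|s|^2$. Then
\begin{equation}\label{nc2}
(iH-V)\Phi=\Phi_0+V^{1/2}\Phi_1,
\end{equation}
where $\Phi_0=i\kappa f(x+s)+i\mathcal E-\rho|W(x+s)|\Phi$ and $\Phi_1=-\rho\Phi$. These functions satisfy
\begin{equation}\label{nc3}
\|\Phi_0\|+\|\Phi_1\|\le\|f\|+C_d\,\eps\|w\|+C_\eps\mathcal R(w).
\end{equation}

\noindent{\bf Step 3. Dispersion.}
Take the Fourier transform in $s$, with dual variable $\xi$. It commutes with $\Pi$. Call an operator on $L^2(\R^{2d}_{x,\xi})$ \emph{elementary} if it has the form $\Psi\mapsto e^{i\vartheta}\,\Psi\circ\Theta$, where $\vartheta$ is a real function and $\Theta$ is a measure preserving homeomorphism. Such operators form a group of unitary operators.

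Let $q=g^{jk}(x)\xi_j\xi_k$. After the Fourier transform, $H_0=-iH_q-q$. Hence $H_0$ generates the elementary operators $e^{itH_0}\Psi=e^{-itq}\,\Psi\circ\exp(tH_q)$. This defines the self-adjoint realization of $H$, whose domain contains the Schwartz class.

For $\delta>0$, with $\gamma_N$ the standard Gaussian measure on $\R^N$, we have
\[
e^{-\delta V}=\int\exp\Big(i\sqrt{2\delta}\,\eta\cdot\big(W(x)+s_l\partial_lW(x)\big)\Big)\,d\gamma_N(\eta).
\]
After the Fourier transform, the integrand is a phase factor times a translation in $\xi$ depending on $x$. So $e^{-\delta V}$ is an average of elementary operators.

Let $V_\delta=\delta^{-1}(1-e^{-\delta V})$, a bounded nonnegative function, and $S(t)=e^{t(iH-V_\delta)}$. Its Dyson series is
\[
S(t)=e^{-t/\delta}\sum_{m\ge0}\delta^{-m}\!\!\int\limits_{0<t_1<\dots<t_m<t}\!\!e^{i(t-t_m)H}e^{-\delta V}\cdots e^{-\delta V}e^{it_1H}\,dt_1\cdots dt_m ,
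\]
and the total weight of this series is one. It follows that $S(t)$ is an average of operators $U\otimes e^{-it\Delta_y}$ with $U$ elementary. Hence $S(t)S(t')^*$ is an average of operators $U\otimes e^{-i(t-t')\Delta_y}$ with $U$ elementary.

Consider two slabs $\Sigma=\{|n\cdot y-c|\le2\eps\}$ and $\Sigma'=\{|n'\cdot y-c'|\le2\eps\}$, with unit normals satisfying $n\cdot n'\ge1/2$. We claim that
\begin{equation}\label{slab}
\|\ind_\Sigma\,e^{-it\Delta_y}\,\ind_{\Sigma'}\|\le2\eps|t|^{-1/2}.
\end{equation}
Indeed, $e^{-it\Delta_y}(n'\cdot y)e^{it\Delta_y}=n'\cdot(y+2tD_y)$. A metaplectic transformation takes $n\cdot y$ to $y_1$ and this operator to $2t(n\cdot n')D_{y_1}$. Then \eqref{slab} follows from the one-dimensional Hilbert-Schmidt bound $\|\ind_I(y_1)\ind_J(D_{y_1})\|^2\le|I||J|/2\pi$.

Partition $S^{d-1}$ into finitely many Borel sets on each of which $n\cdot n'\ge1/2$. Split $\Pi=\sum\Pi_l$ according to the set containing $n(x)$. An elementary operator only rearranges the fibers $L^2(\R^d_y)$ and multiplies them by phases. So \eqref{slab} gives, after averaging,
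\[
\|\Pi_lS(t)S(t')^*\Pi_l\|\le2\eps|t-t'|^{-1/2}.
\]
By the $TT^*$ argument and Schur's test, uniformly in $\delta$,
\begin{equation}\label{nc4}
\int_0^1\|\Pi S(t)\Phi\|^2dt\le C_d\,\eps\|\Phi\|^2 .
\end{equation}

\noindent{\bf Step 4. Conclusion.}
The energy identity for $S(t)^*$ gives $\int_0^\infty\|V_\delta^{1/2}S(t)^*\Psi\|^2dt\le\frac12\|\Psi\|^2$. By duality,
\[
\Big\|\int_0^tS(t')V_\delta^{1/2}\Phi_1\,dt'\Big\|\le\|\Phi_1\|,\qquad0\le t\le1 .
\]
Since $\Phi$ and $\Phi_1$ have compact support, replacing $V$ by $V_\delta$ in \eqref{nc2} produces an error which is $o(1)$ in $L^2$ as $\delta\to0$. From $S(t)\Phi-\Phi=\int_0^tS(t')(iH-V_\delta)\Phi\,dt'$ we get
\[
\|\Pi\Phi\|\le\|\Pi S(t)\Phi\|+\|\Phi_0\|+\|\Phi_1\|+o(1),\qquad0\le t\le1 .
\]
Take the $L^2(0,1)$ norm and let $\delta\to0$. With \eqref{nc1}, \eqref{nc3} and \eqref{nc4}, this proves \eqref{nc}.
\end{proof}

The zero set of $a$ need not be flat at any prescribed scale. We select a suitable scale by the pigeonhole principle.

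\begin{theorem}\label{th-local}
Let $k\ge4$ be even, $a\in C^k$ and $\beta=0$. Suppose that \eqref{quasi} holds along a sequence $h\to0$, with $\|f\|=o(h^{k/2-1})$. Then $\|v\|_{\omega'}\to0$ for each compact set $\omega'\subset\omega_k$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem-sub}, it suffices to show that $v\to0$ in $L^2$ near a point $x_0\in\Omega$ with $2<m=\ord_{x_0}a\le k$. Choose coordinates with $x_0=0$ and inverse metric $g(0)=I$. We use Lebesgue measure in these coordinates. Let $A_j(x)=\max_{|\alpha|=j}|\partial^\alpha a(x)|$, and let $N_m$ be the number of multi-indices of length less than $m$.

The parameters are chosen in the following order. First take $\eps$ with $N_mC_d\,\eps^{1/2}\le1/8$. Next take a ball $B$ centered at $0$, so small that $c_0\le A_m\le2c_0$ on $2B$ for some $c_0>0$, and that $g|_B$ has an extension as in Theorem \ref{th-nc} with $N_mC_\eps\|g-I\|_\infty\le1/8$. Extend $\sigma|_B$ to a compactly supported $C^{1,1}$ map. Let $\Lambda$ be large in terms of $\eps,d,m$. Finally fix $\tau\in(0,1)$.

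Let $w=\psi v$, with $\psi\in C_0^\infty(B)$. By Lemma \ref{lem-apriori} and elliptic regularity,
\begin{equation}\label{loc1}
\|(h^2g^{jk}D_jD_k-1+ib)w\|+\|\sigma w\|\lesssim h,\qquad\|h\nabla w\|+\|h^2\nabla^2w\|\lesssim1 .
\end{equation}

\noindent{\bf Choice of a scale.}
Consider the $16m^2$ scales $\ell=\Lambda^{-2l}(\tau h)^{1/2}$, $1\le l\le16m^2$. We say that $j\in\{0,\dots,m\}$ dominates at $x\in B$ if
\[
\ell^iA_i(x)\le\Lambda^{-1}\ell^jA_j(x)\qquad\text{for all }i\in\{0,\dots,m\}\setminus\{j\}.
\]
If no index dominates, then $\Lambda^{-1}<\ell^{i-j}A_i(x)/A_j(x)<\Lambda$ for some $i<j$. For given $x,i,j$, this holds for at most one scale. So each $x$ lacks a dominating index for at most $m^2$ scales. We may therefore fix a scale $\ell$, depending on $h$, at which the set $F_*$ of such points satisfies
\begin{equation}\label{loc2}
\|w\|_{F_*}\le\tfrac14\|w\|.
\end{equation}

\noindent{\bf Points where $0$ dominates.}
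Call this set $F_+$. By Taylor's formula, $a\ge a(x)/2\ge c_0\ell^m$ on $B(x,\ell)$ for $x\in F_+$. Apply \eqref{re} with $\phi=(1-\dist(\cdot,F_+)/\ell)_+$. By \eqref{im}, $\int a|h\nabla u|^2=o(h^{k/2})$, and in particular $\|(1+b)h\nabla u\|\lesssim1$. Since $m\le k$, we obtain
\begin{equation}\label{loc3}
\|w\|_{F_+}^2\lesssim\ell^{-m}\int a|h\nabla u|^2+h+h/\ell=o(1).
\end{equation}

\noindent{\bf Points where some $j\ge1$ dominates.}
At such a point $x$ there is $\alpha$, with $|\alpha|=j-1$, such that $\phi=\partial^\alpha a$ satisfies $|\nabla\phi(x)|\ge A_j(x)>0$. For small $h$,
\begin{equation}\label{loc4}
|\phi(x)|\le\frac{\eps\ell}4|\nabla\phi(x)|,\qquad
\sup_{|x'-x|\le\eps^{-2}\ell}|\nabla\phi(x')-\nabla\phi(x)|\le\frac{\eps^3}8|\nabla\phi(x)|.
\end{equation}
The first inequality holds because $j$ dominates. For $j<m$, the second follows from Taylor's formula, since $\Lambda$ is large. For $j=m$, it follows from the uniform continuity of $\nabla^ma$.

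Let $F_\alpha$ be the set of $x\in B$ at which $\nabla\phi(x)\ne0$ and \eqref{loc4} holds. For $x\in F_\alpha$ and $|x'-x|\le\eps^{-2}\ell$, we have $\nabla\phi(x')\neq0$ and
\[
|\phi(x')+\nabla\phi(x')\cdot(x-x')|\le\frac{\eps\ell}2|\nabla\phi(x)|\le\eps\ell|\nabla\phi(x')|.
\]
Thus $\ell^{-1}F_\alpha$ is $\eps$-flat.

Apply Theorem \ref{th-nc} to $\widetilde w=\ell^{d/2}w(\ell\,\cdot)$, with the matrix $g(\ell\,\cdot)$, with $E=\ell^2/h^2$, and with $W=\ell h^{-3/2}\sigma(\ell\,\cdot)$. Recall that $\ell^2\le\tau h$. By \eqref{loc1}, the middle term on the right of \eqref{nc} is $O(\tau)$, and
\[
\|\nabla\widetilde w\|\lesssim\ell/h,\qquad\|\nabla^2\widetilde w\|\lesssim\ell^2/h^2,\qquad\|\nabla^2W\|_\infty\lesssim\tau^{3/2},\qquad\|W\widetilde w\|\lesssim1 .
\]
The first and second derivatives of $g(\ell\,\cdot)$ are $O(\ell)$ and $O(\ell^2)$. Hence $\mathcal R(\widetilde w)\le\|g-I\|_\infty\|w\|+C(\tau+\ell)$, and
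\[
\|w\|_{F_\alpha}\le\frac1{4N_m}\|w\|+C(\tau+\ell),
\]
with $C$ independent of $\tau$ and $h$. Summing over $\alpha$ and adding \eqref{loc2} and \eqref{loc3}, we get $\|w\|\le\frac12\|w\|+C\tau+o(1)$. Since $\tau$ is arbitrary, $\|w\|\to0$.
\end{proof}

\section{Resolvent Estimate}

For $\beta=0$, a qualitative form of the next estimate follows from the propagation result of Burq and Sun \cite{BS}. The polynomial remainder and the dependence on $\beta$ allow us to enter a logarithmic region to the left of the imaginary axis.

\begin{theorem}\label{th-prop}
Let $\omega$ be open in $\overline\Omega$ and control $\Omega$. There are a compact set $\omega'\subset\omega$ and $C>0$ such that, for small $h$ and $0\le\beta\le\log(1/h)$, \eqref{quasi} implies
\begin{equation}\label{prop}
1\le Ce^{C\beta}\big(\|v\|_{\omega'}^2+h^{-1}\|f\|+h^{1/16}\big).
\end{equation}
\end{theorem}

\begin{proof}
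Take $G$ and $\theta$ from Lemma \ref{lem-escape}. Put $\omega'=\supp\theta\cap\overline\Omega$ and $K=1+4\beta$. We first quantize $e^{KG}$. Near $\Gamma$, set
\[
q_0=\chi_0(K^2\varrho)e^{KG_0}\cosh(KG_1\sqrt\varrho),\qquad
q_1=\chi_0(K^2\varrho)e^{KG_0}\frac{\sinh(KG_1\sqrt\varrho)}{\sqrt\varrho},
\]
where $\chi_0\ge0$ is smooth, equal to $1$ on $[0,\infty)$ and to $0$ on $(-\infty,-c]$. The hyperbolic factors are entire functions of $\varrho$. So $q_0,q_1$ are smooth and compactly supported in $\xi'$, and $q_0+q_1\xi_r=e^{KG}$ on $\{p=0\}$. Since $G_1>0$ on $Z_\Gamma$, we have $q_1\ge0$ on all of $T^*\Gamma$ if $c$ is small, independently of $K$.

Let $\chi_1(r)$ be a cutoff equal to $1$ near $\Gamma$, and let $\psi\in C_0^\infty(\R)$ be real and equal to $1$ near $0$. Define $Q\in\mathcal O^1$ as the formally symmetric part of
\[
\Op_h\big((1-\chi_1)\psi(p)e^{KG}\big)+\chi_1\big(\Op_h(q_0)+\Op_h(q_1)hD_r\big).
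\]
Then $B=ih^{-1}[P_0,Q]\in\mathcal O^2$. On $\{p=0\}$, the principal symbols of $Q$ and $B$ are $e^{KG}$ and $K(H_pG)e^{KG}$. Below, $M$ denotes a quantity $Ce^{C\beta}$, with $C$ allowed to grow from line to line. Both $Q$ and $B$ have size $M$.

By Lemma \ref{lem-escape}, on $\{p=0\}$ over a neighborhood of $\overline\Omega$,
\[
(KH_pG-4\beta)e^{KG}\ge(1-K\theta)e^{KG}\ge1-M\theta .
\]
Apply Lemma \ref{lem-garding} to $B-4\beta Q+M\theta-1$, and use Lemma \ref{lem-sub}. This gives
\begin{equation}\label{p1}
\|v\|^2\le\Re\big((B-4\beta Q)v\,|\,v\big)+M\|v\|^2_{\omega'}+Mh^{1/4}.
\end{equation}
Let $Q_1$ be the coefficient of $hD_r$ in $Q$ at $r=0$. Green's formula, extended by density to $H^2\cap H^1_0$, gives
\[
(Bv\,|\,v)=2h^{-1}\Im(P_0v\,|\,Qv)-(Q_1h\partial_nv\,|\,h\partial_nv)_\Gamma .
\]
Inserting \eqref{def-v}, we find
\begin{equation}\label{p2}
\big((B-4\beta Q)v\,|\,v\big)=-(Q_1h\partial_nv\,|\,h\partial_nv)_\Gamma-\frac2h\Re(bv\,|\,Qv)+\frac2h\Im(R\,|\,Qv).
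\end{equation}
We bound the three terms from above.

Since $q_1\ge0$ on $T^*\Gamma$, the sharp G\aa rding inequality on $\Gamma$ bounds the first term by $MT(v)^2\le Mh^{1/2}$.

For the second term, \eqref{sos} gives
\[
h^{-1}(bv\,|\,Qv)=\sum_j(w_j\,|\,Qw_j)+h^{-1}\sum_j(w_j\,|\,[\sigma_j,Q]v).
\]
By Lemmas \ref{lem-garding} and \ref{lem-sub}, the first sum is at least $-Mh^{1/16}$. By \eqref{schur2} and Lemma \ref{lem-sub}, the remaining term has modulus at most $Mh^{1/16}$.

For the third term, \eqref{ap2} gives
\[
|(R\,|\,Qv)|\lesssim M(\|f\|+h^2)+\|a^{1/2}h\nabla u\|\,\big\||\nabla\sigma|Qv\big\|+h^{-1/2}\|b^{3/2}u\|_{\{b\le2\}}\big\||\sigma|Qv\big\|.
\]
By \eqref{schur1} and Lemmas \ref{lem-apriori} and \ref{lem-sub}, $\||\nabla\sigma|Qv\|\le Mh^{1/16}$ and $\||\sigma|Qv\|\le Mh$. With \eqref{ap1} we obtain
\[
h^{-1}|(R\,|\,Qv)|\le M\big(h^{-1}\|f\|+h^{1/16}\big).
\]
Insert these bounds in \eqref{p1}--\eqref{p2}. Since $\|v\|\ge1/2$ for small $h$, \eqref{prop} follows.
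\end{proof}

\noindent{\bf Proof of the decay statements in Theorems \ref{th-exp} and \ref{th-poly}.}
Suppose that $\omega_k$ controls $\Omega$, with $k\ge4$, and take $\beta=0$. We claim that $\|u\|\lesssim h^{1-k/2}\|Pu\|$ for small $h$. Otherwise there is a sequence as in Theorem \ref{th-local}. Along it, the right side of \eqref{prop}, with $\omega=\omega_k$, tends to zero, which is absurd. By Lemma \ref{lem-red},
\[
\|(\A-i\lambda)^{-1}\|\lesssim(1+|\lambda|)^{(k-4)/2},\qquad\lambda\in\R .
\]
For $k=4$, the Gearhart-Pr\"uss theorem \cite{Pruss} gives exponential stability. For a bounded semigroup on a Hilbert space with $i\R\subset\rho(\A)$, a resolvent bound $O(|\lambda|^s)$ with $s>0$ is equivalent to $\|e^{t\A}\A^{-1}\|=O(t^{-1/s})$ (\cite{BT}). This gives the rate for $k\ge6$.\hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{th-diff}.}
Take $\omega=\omega_2$. By Lemma \ref{lem-sub} and Theorem \ref{th-prop}, \eqref{quasi} implies $1\le Ce^{C\beta}(h^{-1}\|f\|+h^{1/16})$. Choose $c\in(0,1)$ with $Cc\le1/32$. For $\beta\le c\log(1/h)$ and small $h$, we get $\|f\|\gtrsim h^{1+1/32}$. By Lemma \ref{lem-red}, for $|\Im z|$ large,
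\[
z\in\rho(\A),\quad\|(\A-z)^{-1}\|\lesssim|\Im z|^{1/32}\qquad\text{if }-c\log|\Im z|\le\Re z\le0 .
\]
For a contraction semigroup, a resolvent bound $O(|\Im z|)$ in such a region implies eventual differentiability (\cite[Chapter 2, Theorem 4.7]{Pazy}). The semigroup is then eventually norm continuous, so its growth bound equals its spectral bound.\hfill$\Box$

\begin{remark}
To see the optimality in Theorem \ref{th-poly}, take $a=x_3^k$ on $S^2$, $u=(x_1+ix_2)^l$, $\lambda^2=l(l+1)$ and $Y=(u/(i\lambda),u)$. Since $|u|=(1-x_3^2)^{l/2}$,
\[
\|(\A-i\lambda)Y\|_\HH=\|\Div(a\nabla u)\|\lesssim\lambda^{2-k/2}\|Y\|_\HH .
\]
By the equivalence in \cite{BT}, the exponent $2/(k-4)$ cannot be increased.
\end{remark}

\section{Necessity of the Geometric Condition}

\begin{lemma}\label{lem-nec}
Let $w=w_\lambda$ be smooth on $[0,T]\times\overline\Omega$, with $Z=(w,w_t)$ taking values in $\HH$ and $\|Z(0)\|_\HH=1$. Suppose that, as $\lambda\to\infty$,
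\begin{equation}\label{nec}
\int_0^T\big(\|w_{tt}-\Delta w\|^2+\|a^{1/2}\nabla w_t\|^2\big)dt\to0 .
\end{equation}
Then $\|e^{T\A}\|=1$.
\end{lemma}

\begin{proof}
The undamped energy identity gives $\|Z(T)\|_\HH\to1$. The difference $Y=(y_1,y_2)=e^{t\A}Z(0)-Z(t)$ satisfies
\begin{align*}
\frac12\frac d{dt}\|Y\|_\HH^2&=-\|a^{1/2}\nabla y_2\|^2-\Re(a\nabla w_t\,|\,\nabla y_2)-\Re(w_{tt}-\Delta w\,|\,y_2)\\
&\le\|a^{1/2}\nabla w_t\|^2+\|w_{tt}-\Delta w\|^2+\|Y\|_\HH^2 .
\end{align*}
By Gronwall's lemma, $Y(T)\to0$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{th-exp}.}
Let $\gamma$ be a ray which does not meet $\omega_4$. In the cases below we verify \eqref{nec} for arbitrarily large $T$. This excludes exponential stability.

\medskip\noindent{\bf Transversal rays.}
All derivatives of $a$ of order at most four vanish on $\gamma$, by continuity also at the reflection points. Hence $a(x)=o(\dist(x,\gamma(t))^4)$, uniformly in $t$. We may assume that $\gamma(0),\gamma(T)\in\Omega$.

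We use Gaussian beams with transversal reflections \cite{Ralston}, taken to a high order and with the negligible boundary value subtracted. They are smooth functions $w$, vanishing on $\Gamma$ and of unit initial energy, such that on $[0,T]$
\[
\|w_{tt}-\Delta w\|\lesssim\lambda^{-1/2},\qquad|\nabla w_t|\lesssim\lambda^{1+d/4}e^{-c\lambda\dist(x,\gamma(t))^2}+\lambda^{-1}.
\]
If $\Gamma=\emptyset$ we also subtract the mean of $w$, which is $O(\lambda^{-\infty})$ together with its time derivatives. Then $\|a^{1/2}\nabla w_t\|^2=\lambda^2o(\lambda^{-2})$, and \eqref{nec} holds. This proves the second assertion of the theorem, and case (i).

\medskip\noindent{\bf Gliding rays.}
If $\Gamma$ is strictly convex, a ray which is not transversal is a geodesic of $\Gamma$ (\cite{MS}). Along $\gamma$ we have $\ord a>2$, hence $\ord a\ge4$, because $a\ge0$ on $\widetilde\Omega$. Moreover, the derivatives of $a|_\Gamma$ of order at most four vanish on $\gamma$. In case (iii) this is the hypothesis. In case (ii) it holds because $\gamma$ covers a component of $\Gamma$. Writing $\delta=\dist_\Gamma(x',\gamma(t))$, we get
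\begin{equation}\label{a-glide}
a(r,x')\le o(\delta^4)+Cr(r+\delta)^3 .
\end{equation}

We use a whispering gallery ansatz, as in \cite{BB}. Let $U=\lambda^{(d-1)/4}A(t,x')e^{i\lambda\varphi(t,x')}$ be a Gaussian beam on $\Gamma$ along $\gamma$. Thus $\Im\varphi\ge c\delta^2$, $\varphi_t=-1$ and $\nabla\varphi=\dot\gamma$ on the ray, $\|U\|_\Gamma\asymp1$, and $\|U_{tt}-\Delta_\Gamma U\|_\Gamma\lesssim\lambda^{1/2}$. Let $\kappa(t)>0$ be the normal curvature of $\Gamma$ in the direction $\dot\gamma(t)$, let $s=(2\kappa)^{1/3}$, and let $-z_0$ be a zero of the Airy function. Put
\[
\Psi(t,r)=\lambda^{1/3}s^{1/2}\Ai(\lambda^{2/3}sr-z_0)\exp\Big(-\frac i2\lambda^{1/3}z_0\int_0^ts^2\,dt'-\frac{i\lambda\dot s}{2s}r^2\Big).
\]
Then $\Psi(t,0)=0$ and $\|\Psi\|_{(0,\infty)}\asymp1$. The Airy equation gives, in $L^2(0,\infty)$,
\[
2i\lambda\Psi_t+\Psi_{rr}-2\kappa\lambda^2r\Psi=O(\lambda^2r^2)\Psi=O(\lambda^{2/3}).
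\]
Also $\Psi_t=O(\lambda^{1/3})$, $\Psi_{tt}$ and $\Psi_r$ are $O(\lambda^{2/3})$, and $r^j\Psi=O(\lambda^{-2j/3})$.

Write $\Delta=\partial_r^2+O(1)\partial_r+\Delta_r$, where $\Delta_r$ is the Laplacian of the parallel hypersurface. In $L^2(\Gamma)$,
\[
U_t=-i\lambda U+O(\lambda^{1/2}),\qquad(\Delta_r-\Delta_\Gamma)U=-2\kappa\lambda^2rU+O(r\lambda^{3/2}+r^2\lambda^2).
\]
Consequently, in $L^2$ near $\Gamma$,
\[
(\partial_t^2-\Delta)(U\Psi)=-U\big(2i\lambda\Psi_t+\Psi_{rr}-2\kappa\lambda^2r\Psi\big)+O(\lambda^{5/6})=O(\lambda^{5/6}).
\]
The function $w=\lambda^{-1}\chi_1(r)U\Psi$ has energy bounded above and below, and $\|w_{tt}-\Delta w\|\lesssim\lambda^{-1/6}$. It decays rapidly outside the region $\delta\lesssim\lambda^{-1/2}$, $r\lesssim\lambda^{-2/3}$. By \eqref{a-glide},
\[
\|a^{1/2}\nabla w_t\|^2\lesssim\lambda^2\big(o(\lambda^{-2})+\lambda^{-2/3}\lambda^{-3/2}\big)=o(1).
\]
After normalization, \eqref{nec} holds. This proves cases (ii) and (iii).\hfill$\Box$

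\begin{thebibliography}{99}\small
\bibitem{AHR} K. Ammari, F. Hassine and L. Robbiano, Stabilization for the wave equation with singular Kelvin-Voigt damping, Arch. Ration. Mech. Anal. 236 (2020).
\bibitem{BB} V. M. Babich and V. S. Buldyrev, Short-Wavelength Diffraction Theory, Springer, 1991.
\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, SIAM J. Control Optim. 30 (1992).
\bibitem{BT} A. Borichev and Y. Tomilov, Optimal polynomial decay of functions and operator semigroups, Math. Ann. 347 (2010).
\bibitem{Burq} N. Burq, Decays for Kelvin-Voigt damped wave equations I: the black box perturbative method, SIAM J. Control Optim. 58 (2020).
\bibitem{BC} N. Burq and H. Christianson, Imperfect geometric control and overdamping for the damped wave equation, Comm. Math. Phys. 336 (2015).
\bibitem{BDL} N. Burq, B. Dehman and J. Le Rousseau, Measure and continuous vector field at a boundary II: geodesics and support propagation, arXiv:2407.02259.
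\bibitem{BL} N. Burq and G. Lebeau, Mesures de d\'efaut de compacit\'e, application au syst\`eme de Lam\'e, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
\bibitem{BS} N. Burq and C. Sun, Decay rates for Kelvin-Voigt damped wave equations II: the geometric control condition, Proc. Amer. Math. Soc. 150 (2022).
\bibitem{BS2} N. Burq and C. Sun, Decay for the Kelvin-Voigt damped wave equation: piecewise smooth damping, J. Lond. Math. Soc. 106 (2022).
\bibitem{BZ} N. Burq and C. Zuily, Concentration of Laplace eigenfunctions and stabilization of weakly damped wave equation, Comm. Math. Phys. 345 (2016).
\bibitem{FP} C. Fefferman and D. H. Phong, On positivity of pseudo-differential operators, Proc. Natl. Acad. Sci. USA 75 (1978).
\bibitem{HLZ} Z.-J. Han, Z. Liu and Q. Zhang, Sharp stability of a string with local degenerate Kelvin-Voigt damping, Z. Angew. Math. Mech. 102 (2022).
\bibitem{KT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math. 58 (2005).
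\bibitem{Kos} A. Kossakowski, On quantum statistical mechanics of non-Hamiltonian systems, Rep. Math. Phys. 3 (1972).
\bibitem{LM} N. Lerner and Y. Morimoto, On the Fefferman-Phong inequality and a Wiener-type algebra of pseudodifferential operators, Publ. RIMS 43 (2007).
\bibitem{LLZ} K. Liu, Z. Liu and Q. Zhang, Eventual differentiability of a string with local Kelvin-Voigt damping, ESAIM Control Optim. Calc. Var. 23 (2017).
\bibitem{LR} K. Liu and B. Rao, Exponential stability for the wave equations with local Kelvin-Voigt damping, Z. Angew. Math. Phys. 57 (2006).
\bibitem{MS} R. Melrose and J. Sj\"ostrand, Singularities of boundary value problems I, II, Comm. Pure Appl. Math. 31 (1978) and 35 (1982).
\bibitem{Miller} L. Miller, Escape function conditions for the observation, control, and stabilization of the wave equation, SIAM J. Control Optim. 41 (2002).
\bibitem{Pazy} A. Pazy, Semigroups of Linear Operators and Applications to Partial Differential Equations, Springer, 1983.
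\bibitem{Pruss} J. Pr\"uss, On the spectrum of $C_0$-semigroups, Trans. Amer. Math. Soc. 284 (1984).
\bibitem{Ralston} J. Ralston, Gaussian beams and the propagation of singularities, in Studies in Partial Differential Equations, MAA Stud. Math. 23, 1982.
\bibitem{Renardy} M. Renardy, On localized Kelvin-Voigt damping, Z. Angew. Math. Mech. 84 (2004).
\bibitem{RZ} L. Robbiano and Q. Zhang, Logarithmic decay of a wave equation with Kelvin-Voigt damping, arXiv:1809.03196.
\bibitem{Zworski} M. Zworski, Semiclassical Analysis, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
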